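\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[unicode,pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cd}{\mathrm{cd}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ddiv}{\mathrm{div}}
\newcommand{\cupp}{\mkern-1mu\smile\mkern-1mu}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\km{\mathfrak{m}}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\bC{\mathbb C}
\def\bP{\mathbb P}
\def\bT{\mathbb T}

\begin{document}

\title[Linear bounds for sums of squares over Henselian local fields]
{Linear bounds for sums of squares in function fields over Henselian local fields}
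\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ have transcendence degree $m$ over the fraction field of a Henselian Noetherian local domain of dimension $n\geq 1$, whose residue field has characteristic $0$ and virtual cohomological $2$-dimension $\leq\delta$. We show that the Pythagoras number of $F$ is at most $2^{\delta}+2\delta+4(n+m)$, where the known bound was $2^{n+m+\delta}-1$. Both the term $2^\delta$ and the linear growth in $n+m$ are necessary. We also find the optimal bound for the level when $\delta$ is large. For excellent rings we prove the further bound $2^{n+m+\delta-1}+1$, which answers a question of Becher and Zaninelli.
\end{abstract}
\maketitle

\section*{Introduction}

The \textit{Pythagoras number} $p(F)$ of a field $F$ is the least $p$ such that $p$ squares suffice to write any sum of squares of $F$. Its \textit{level} $s(F)$ is the least number of squares adding up to $-1$. Both may be infinite, and $s(F)$ is infinite exactly when $F$ is formally real. Pfister proved that a finite level is a power of $2$, and that $p(F)\leq 2^n$ when $F$ has transcendence degree $n$ over $\R$ (see \cite[Chapter XI]{Lam}).

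Choi, Dai, Lam and Reznick \cite[\S 9]{CDLR} conjectured the local counterpart $p(\R((x_1,\dots,x_n)))\leq 2^{n-1}$. They settled the case $n\leq 2$, Hu \cite{Hu} the case $n=3$, and Benoist \cite[Theorem 0.1]{Benoist} the general case. Our results imply that the true growth is linear, over any field of coefficients.

\begin{thm}
\label{consmain}
Let $k$ be a formally real field and let $K:=k((x_1,\dots,x_n))$, $n\geq 1$.
\begin{enumerate}[(i)]
\item One has $p(k)+n-1\leq p(K)\leq 3p(k)+4n$.
\item If $k=\R$, every finite extension $F$ of $K$ satisfies $p(F)\leq \min(4n,2^{n-1})+1$.
\end{enumerate}
\end{thm}

Becher and Zaninelli \cite[Question 1.1]{BZ} asked whether $p(F)\leq 2^{n-1}+1$ in the situation of (ii). This was known for $n\leq 2$ \cite[Theorem 5.1]{Hu}, and for fields $F$ that are not formally real \cite{Benoist}.

\vspace{1em}

Our main theorem concerns the general setting of \cite[Theorem 0.2]{Benoist}.

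\begin{thm}
\label{thmain}
Let $A$ be a Henselian Noetherian local domain of dimension $n\geq 1$. Assume that its residue field $k$ has characteristic $0$ and that $\cd_2(k[\sqrt{-1}])\leq\delta$. Let $F$ be an extension of $\Frac(A)$ of transcendence degree $m$.
\begin{enumerate}[(i)]
\item If $F$ is not formally real, then $s(F)\leq 2^{\delta}+\delta+3(n+m)$. In particular, $s(F)\leq 2^{\delta}$ as soon as $\delta+3(n+m)<2^{\delta}$.
\item One has $p(F)\leq 2^{\delta}+2\delta+4(n+m)$.
\item If $A$ is excellent, one also has $p(F)\leq 2^{n+m+\delta-1}+1$.
\end{enumerate}
\end{thm}

For $A$ excellent, Benoist obtained $s(F)\leq 2^{n+m+\delta-1}$ if $F$ is not formally real, and $p(F)\leq 2^{n+m+\delta}-1$ if it is. Thus each dimension doubled the bound, whereas it only adds a constant in (i) and (ii). Assertion (iii) essentially halves Benoist's bound for formally real fields, and is of interest when $n+m+\delta$ is small. For $n+m=2$, bounds of this shape are due to Becher, Grimm and Van Geel \cite[\S 6]{BGvG}, to Hu \cite{Hu}, and to Becher and Zaninelli \cite{BZ}.

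We show in \S\ref{optimality} that, for all $n$, $m$ and $\delta$, some fields as in Theorem \ref{thmain} have Pythagoras number $\geq 2^{\delta}+n+m-1$, and some have finite level $\geq 2^{\delta}$. The bound $s(F)\leq 2^\delta$ is therefore optimal, and so is the order of magnitude of the other bounds in (i) and (ii). We do not determine the best coefficient of $n+m$: for the Pythagoras number, our results only place it between $1$ and $4$.

\vspace{1em}

The cohomological hypothesis on $k$ was regarded in \cite{Benoist} as essential in high dimension. In fact it can be dropped. For a formally real field $k$, let $\tau(k)$ be the covering dimension of its space of real places.

\begin{thm}
\label{thgeneral}
Let $A$ be a Henselian Noetherian local domain of dimension $n\geq 1$ whose residue field $k$ is formally real, with $p(k)<+\infty$. Let $F$ be an extension of $\Frac(A)$ of transcendence degree $m$.
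\begin{enumerate}[(i)]
\item If $F$ is not formally real, then $s(F)\leq p(k)+\tau(k)+3(n+m)$.
\item One has $p(F)\leq p(k)+2\tau(k)+4(n+m)$.
\end{enumerate}
\end{thm}

We prove in Proposition \ref{dimplaces} that $\tau(k)\leq p(k)$ and $\tau(k)\leq\cd_2(k[\sqrt{-1}])$. The upper bounds of Theorem \ref{consmain} then follow from Theorems \ref{thmain} and \ref{thgeneral} applied to $k[[x_1,\dots,x_n]]$. The lower bound is Proposition \ref{proplower}.

\vspace{1em}

The main step towards Theorem \ref{thgeneral} is taken in \S\ref{positive}. There, the Fej\'er--Riesz factorization of a positive polynomial, performed in a compact family, is combined with Scharlau's norm principle to eliminate one variable at the cost of two squares. To apply it, we map a model of $F$ finitely to a product of $n+m-1$ circles, and we treat the complex points lying over real points by topological means (\S\S\ref{level}--\ref{pythagoras}).

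Theorem \ref{thmain} (iii) is proven independently in \S\ref{onemore}. It rests on the purity result of Saito and Sato \cite{SS} in the form given in \cite{Benoist}. The idea of subtracting one well-chosen square goes back to Pourchet \cite{Pourchet}. It also underlies \cite{BZ} and \cite{BenoistQ}, and we follow the latter in working with sections of line bundles.

\subsection*{Notation and conventions}

All rings are commutative $\Q$-algebras. Sets of ring morphisms $\Hom(R,\R)$ and $\Hom(R,\bC)$ carry the topology of pointwise convergence, and elements of $R$ are viewed as functions on them. The real spectrum of a scheme $X$ is denoted by $X_r$. We write $H^q(X)$ for \'etale cohomology with $\Z/2$ coefficients, and $\{a\}\in H^1(X)$ for the Kummer class of a unit $a$.

Our reference for quadratic forms is \cite{Lam}. Recall that $p(F)\leq s(F)+1$. By Voevodsky's theorem \cite{Voevodsky}, the group $H^q(F)$ of a field $F$ is generated by symbols, and a symbol vanishes if and only if the associated Pfister form is isotropic. In particular, for $a\in F^*$ (see \cite[Proposition 2.1]{Benoist} and its proof):
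\begin{equation}
\label{symbol}
a\textrm{ is a sum of }2^j\textrm{ squares}\iff\{-1\}^j\cupp\{a\}=0\in H^{j+1}(F).
\end{equation}

Compact spaces are Hausdorff, and $\dim$ denotes their covering dimension. We use the following facts about compact spaces $W$ and $W'$ (see \cite[Chapter 3]{Engelking} and \cite{Pears}).
\begin{enumerate}
\item[(D1)] One has $\dim W\leq j$ if and only if every continuous map $W\to\R^{j+1}$ is a uniform limit of continuous maps avoiding $0$.
\item[(D2)] One has $\dim W\leq\Ind\, W$, where $\Ind$ is the large inductive dimension.
\item[(D3)] One has $\dim(W\times W')\leq\dim W+\dim W'$ if $W\neq\varnothing$. If there is a continuous map $W\to W'$ with finite fibers, then $\dim W\leq \dim W'$.
\item[(D4)] If $\dim W\leq j$, every real line bundle on $W$ has $j+1$ continuous sections with no common zero. (Up to homotopy, its classifying map factors through a nerve of dimension $\leq j$, hence through $\bP^j(\R)$.)
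\end{enumerate}

\section{Preliminaries}
\label{preliminaries}

The first three paragraphs prepare the proof of Theorem \ref{thgeneral}, and the last one that of Theorem \ref{thmain} (iii).

\subsection{The dimension of the space of real places}
\label{places}

Let $k$ be a formally real field with space of orderings $k_r$. Its \textit{real holomorphy ring} $H(k)$ consists of the elements that are bounded by an integer in each ordering. The following facts are classical (see \cite{Becker} and \cite[\S 9]{LamCBMS}). The localizations of $H(k)$ at prime ideals are valuation rings of $k$. The space $M(k):=\Hom(H(k),\R)$ is compact and identifies with the set of places $k\to\R\cup\{\infty\}$. Taking standard parts defines a continuous surjection $\lambda:k_r\to M(k)$. Let $v_\xi:k^*\to\Gamma_\xi$ be the valuation of a place $\xi\in M(k)$. By the Baer--Krull theorem, $\lambda^{-1}(\xi)$ is an affine space under the $\F_2$-vector space $\Hom(\Gamma_\xi,\{\pm1\})$, where a character $\chi$ multiplies the sign of $a\in k^*$ by $\chi(v_\xi(a))$.

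By the Stone--Weierstrass theorem, $H(k)$ has dense image in the space of continuous real functions on $M(k)$. We set $\tau(k):=\dim M(k)$. This invariant was computed for some rational function fields in two variables in \cite{BKKMP}.

\begin{prop}
\label{dimplaces}
One has $\tau(k)\leq p(k)$ and $\tau(k)\leq\cd_2(k[\sqrt{-1}])$.
\end{prop}

\begin{proof}
Assume that $p:=p(k)$ is finite. Let $f\in H(k)^{p+1}$ be nonzero. As $c:=\sum f_i^2$ is a sum of $p$ squares, the form $\langle 1\rangle^{\oplus (p+1)}$ contains $\langle c,1\rangle$. By Witt cancellation, there is a vector $g\in k^{p+1}$ orthogonal to $f$ with $\sum g_i^2=1$. Its coordinates lie in $H(k)$. For $\varepsilon\in\Q^*$, the map $f+\varepsilon g:M(k)\to\R^{p+1}$ avoids $0$, because $\sum(f_i+\varepsilon g_i)^2=c+\varepsilon^2$. The first inequality follows from (D1) and the density of $H(k)$.

Assume that $\delta:=\cd_2(k[\sqrt{-1}])$ is finite, and let $\xi\in M(k)$. As its residue field is formally real, $v_\xi$ extends to $k[\sqrt{-1}]$ with the same value group. If the valuations of $a_0,\dots,a_\delta\in k^*$ were independent in $\Gamma_\xi/2$, the Pfister form $\bigotimes_i\langle 1,-a_i\rangle$ would be anisotropic over $k[\sqrt{-1}]$, its coefficients having distinct valuations in $\Gamma_\xi/2$. This is impossible since $H^{\delta+1}(k[\sqrt{-1}])=0$. So the fibers of $\lambda$ are affine spaces of dimension $\leq\delta$.

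We now argue as for Hurewicz's theorem on dimension-raising maps. By (D2), it suffices to prove the following claim: if $Y\subset k_r$ is closed and meets each fiber of $\lambda$ in a possibly empty affine subspace of dimension $\leq j$, then $\Ind\,\lambda(Y)\leq j$. We use induction on $j$, starting with $j=-1$ and $Y=\varnothing$.

Let $C_+$ and $C_-$ be disjoint closed subsets of $\lambda(Y)$. Choose a nonzero $a\in H(k)$ that is positive on $C_+$ and negative on $C_-$. Let $Y_{\pm}\subset Y$ be the closed subset where $\pm a>0$. The closed sets $\lambda(Y_+)$ and $\lambda(Y_-)$ cover $\lambda(Y)$, and $C_{\pm}\cap\lambda(Y_\mp)=\varnothing$. Hence $C:=\lambda(Y_+)\cap\lambda(Y_-)$ separates $C_+$ from $C_-$. Moreover $C=\lambda(Y')$ with $Y':=Y_+\cap\lambda^{-1}(C)$. For $\xi\in C$, the sign of $a$ is a nonconstant affine function on $Y\cap\lambda^{-1}(\xi)$, so that $Y'\cap\lambda^{-1}(\xi)$ is an affine subspace of dimension $\leq j-1$. By induction $\Ind\, C\leq j-1$, which proves the claim.
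\end{proof}

\subsection{Approximation in finite algebras}

Let $R$ be a ring, let $\Omega\subset\Hom(R,\R)$ be compact, and let $B$ be a finite $R$-algebra. We denote by $Z_B\subset\Hom(B,\bC)$ the set of morphisms whose restriction to $R$ belongs to $\Omega$. It is closed, and each element of $B$ is bounded on it, being integral over $R$. Hence $Z_B$ is compact. The map $Z_B\to\Omega$ has finite fibers. Complex conjugation $z\mapsto\bar z$ acts on $Z_B$, and we let $Z_B^{\R}$ be its fixed locus. A function $f:Z_B\to\bC$ is \textit{equivariant} if $f(\bar z)=\overline{f(z)}$ for all $z$.

\begin{lem}
\label{approx}
Every continuous equivariant function $f:Z_B\to\bC$ is a uniform limit of elements of $B$.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$ and $\omega\in\Omega$. By the Chinese remainder theorem, the finite $\R$-algebra $B\otimes_{R,\omega}\R$ surjects onto the space of equivariant functions on the fiber of $Z_B$ over $\omega$. The image of $B$ in this space is a $\Q$-subspace spanning it over $\R$, hence is dense. So some $b\in B$ satisfies $|f-b|<\varepsilon$ over $\omega$, and therefore over a neighborhood of $\omega$. A partition of unity on $\Omega$ yields $b_i\in B$ and continuous functions $\rho_i:\Omega\to\R$ with $|f-\sum\rho_ib_i|<\varepsilon$ on $Z_B$. By the Stone--Weierstrass theorem, the $\rho_i$ are uniform limits of elements of $R$.
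\end{proof}

\subsection{Finite projections}

The next proposition is a form of Noether normalization over an arbitrary base. The morphism it provides need not be dominant.

\begin{prop}
\label{projection}
Let $R$ be a ring, let $N\geq 1$ and $e\geq 0$, and let $X\subset\bP^N_R$ be a closed subscheme whose fibers over the closed points of $\Spec(R)$ have dimension $\leq e$. Then there are homogeneous polynomials $P_j,Q_j\in\Q[T_0,\dots,T_N]$ with $\deg P_j=\deg Q_j$, for $1\leq j\leq e$, such that
$$X':=\{s_1P_1+t_1Q_1=\dots=s_eP_e+t_eQ_e=0\}\subset X\times(\bP^1)^e$$
is finite over $(\bP^1_R)^e$. Here $[s_j:t_j]$ are the coordinates of the $j$-th factor.
\end{prop}

\begin{proof}
A finite set $J$ of homogeneous equations of $X$ defines a closed subscheme $Y_J\subset\bP^N_{R_J}$, where $R_J\subset R$ is the $\Q$-algebra generated by their coefficients. Let $S_J\subset\Spec(R_J)$ be the open set over which the fibers of $Y_J$ have dimension $\leq e$. The inverse images of the $S_J$ in $\Spec(R)$ form a directed family of open sets whose union contains all closed points. By quasi-compactness, one of them is $\Spec(R)$. It is thus enough to prove the statement for a closed subscheme $Y\subset\bP^N_S$ all of whose fibers have dimension $\leq e$, where $S$ is of finite type over $\Q$.

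We use induction on $e$. If $e=0$, then $Y\to S$ is proper and quasi-finite, hence finite. Assume that $e\geq 1$. Let $V$ be the affine space over $\Q$ of forms of degree $l:=\dim S+1$. Let $W\subset S\times V$ be the closed set of pairs $(x,P)$ such that $Y_x\cap\{P=0\}$ has dimension $e$. Vanishing on a given projective variety of positive dimension imposes at least $l+1$ linear conditions on $V$. So the fibers of $W\to S$ have codimension $\geq l+1$ in $V$, and the closure of the image of $W$ in $V$ is a cone of codimension $\geq 2$. Choose a plane in $V$, with basis $P_1,Q_1\in V(\Q)$, containing no nonzero geometric point of this cone. The fibers of $\{s_1P_1+t_1Q_1=0\}\subset Y\times\bP^1$ over $S\times\bP^1$ have dimension $\leq e-1$, and the induction hypothesis applies.
\end{proof}

We will apply it over the following ring.

\begin{lem}
\label{fibers}
Let $A$, $k$ and $F$ be as in Theorem \ref{thgeneral}, and let $R\subset A$ be the inverse image of $H(k)$. Let $X\subset\bP^N_R$ be defined by all the forms that vanish at a given point of $\bP^N(F)$. Then the fibers of $X$ over the closed points of $\Spec(R)$ have dimension $\leq n+m-1$.
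\end{lem}

\begin{proof}
Let $\km\subset A$ be the maximal ideal. It is an ideal of $R$, with quotient $H:=H(k)$. As $1+\km\subset R^*$, all closed points of $\Spec(R)$ lie in $\Spec(H)$.

Let $I\subset A[T_0,\dots,T_N]$ be the homogeneous ideal of the given point, and let $\bar I$ be its image in $k[T_0,\dots,T_N]$. The ideal $I$ defines an integral scheme $Y$ dominating $\Spec(A)$, whose function field embeds in $F$. A generic point $y$ of its special fiber $Y_k$ has $\dim\cO_{Y,y}\geq 1$, because $n\geq 1$. The dimension inequality \cite[Theorem 15.5]{Matsumura} therefore gives $\dim Y_k\leq n+m-1$.

An element of $I$ whose reduction has coefficients in $H$ has coefficients in $R$. So the restriction of $X$ to $\Spec(H)$ is defined by $\bar I\cap H[T_0,\dots,T_N]$. The graded pieces of the corresponding quotient ring are finitely generated $H$-submodules of the graded pieces of $k[T_0,\dots,T_N]/\bar I$, and span them over $k$. They are free over the local rings of $H$, which are valuation rings. Hence all fibers of $X$ over $\Spec(H)$ have the same Hilbert polynomial as $Y_k$.
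\end{proof}

\subsection{Cohomology in high degree}

For a Noetherian $\Q$-scheme $U$, Scheiderer \cite[(7.19.1)]{Scheiderer} constructs maps
$$h_U:H^q(U)\to\bigoplus_{i\geq 0} H^i(U_r,\Z/2).$$
They are functorial in $U$ and satisfy $h_U(\{-1\}\cupp\xi)=h_U(\xi)$. If $\cd_2(U[\sqrt{-1}])$ is finite, they are injective for $q\gg 0$ \cite[\S 7]{Scheiderer}. When $U_r=\varnothing$, the next statement is contained in the proof of \cite[Proposition 2.2]{Benoist}.

\begin{prop}
\label{injective}
Let $A$ and $k$ be as in Theorem \ref{thmain}. Let $X$ be a regular proper $A$-scheme whose reduced special fiber $E$ is a divisor. Let $D\subset X$ be a regular divisor sharing no component with $E$, such that $D\cup E$ has simple normal crossings and $X\setminus D$ is affine. Set $U:=E\setminus D$. If $q>\dim E+\delta$, a class $\xi\in H^q(X\setminus D)$ with $h_U(\xi|_U)=0$ vanishes.
\end{prop}

\begin{proof}
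Under these hypotheses, the restriction map $H^q(X\setminus D)\to H^q(U)$ is bijective by \cite[Proposition 1.1 (iii)]{Benoist}, a variant of \cite[Lemma 3.4]{SS}. As $U$ is affine, one has $\cd_2(U[\sqrt{-1}])\leq\dim E+\delta$ by \cite[Expos\'e XIV, Corollaire 3.2]{SGA4}. The exact sequences $H^i(U[\sqrt{-1}])\to H^i(U)\to H^{i+1}(U)$ then show that cup product with $\{-1\}$ is injective on $H^i(U)$ for $i\geq q$. Since $\{-1\}^j\cupp\xi|_U=0$ for $j\gg0$ by Scheiderer's theorem, we get $\xi|_U=0$.
\end{proof}

\section{Sums of squares}
\label{sos}

\subsection{Positive polynomials}
\label{positive}

In \S\ref{positive}, we fix a ring $R$ and a compact subset $\Omega\subset\Hom(R,\R)$.

\begin{prop}
\label{onestep}
Let $F$ be a field that is an $R$-algebra. Let $P\in R[s,t]$ be a form of degree $2D$ that is positive definite at every point of $\Omega$. Then there exists $c\in R$, positive on $\Omega$, such that every value of $P$ on $F^2$ can be written $x_1^2+x_2^2+c(x_3^2+x_4^2)$ with $x_i\in F$.
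\end{prop}

\begin{proof}
If $D=0$, take $c=P$. If $P$ vanishes in $F[s,t]$, take $c=1$. Otherwise, after a linear change of variables over $\Q$, we may assume that $\mu:=P(0,1)$ is nonzero in $F$. Write $P(1,t)=\sum_j p_jt^j$ and set $Q(t):=t^{2D}+\sum_{j<2D}p_j\mu^{2D-1-j}t^j$, so that
\begin{equation}
\label{monic}
Q(\mu t)=\mu^{2D-1}P(1,t).
\end{equation}
At each point of $\Omega$, one has $\mu>0$ and $Q$ has no real root.

Let $a(t)$ be the generic monic polynomial of degree $D$, and $b(t)$ the generic polynomial of degree $<D$. Let $B$ be the $R$-algebra generated by their $2D$ coefficients and by an element $y$, subject to the relations
$$a(t)^2+b(t)^2=Q(t)\quad\textrm{and}\quad y^2=\mu.$$
The map $(a,b)\mapsto a^2+b^2$ is a weighted homogeneous morphism between affine spaces of dimension $2D$ over $\Q$, and its fiber over $t^{2D}$ is a single point. It is thus finite and flat, and the corresponding graded module is free. By base change, $B$ is a finite free $R$-algebra.

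A point of $Z_B$ over $\omega\in\Omega$ amounts to a square root $y$ of $\omega(\mu)$, together with a factorization $\omega(Q)=Q_+Q_-$ into monic complex polynomials $Q_\pm=a\pm\sqrt{-1}\,b$ of degree $D$. Let $Z_0\subset Z_B$ be the locus where $y>0$ and where all the roots of $Q_+$ lie in the upper half-plane. Since $y\neq 0$ and no root is ever real, $Z_0$ is open and closed. It has exactly one point over each $\omega$, and this point is real. It is a reduced point of $\Spec(B\otimes_{R,\omega}\R)$, because $y\neq0$ and $Q_+$ is prime to $Q_-$.

By Lemma \ref{approx}, there is $\phi\in B$ with $|\phi+1|<1$ on $Z_0$ and $|\phi-1|<1$ on $Z_B\setminus Z_0$. The norm $N_{B/R}(\phi+\varepsilon)$ is a monic polynomial in $\varepsilon$. After adding a small rational number to $\phi$, we may thus assume that $c:=-N_{B/R}(\phi)$ is nonzero in $F$. The value of $-c$ at $\omega\in\Omega$ is the product of the values of $\phi$ on the fiber over $\omega$, counted with multiplicities. The point of $Z_0$ contributes one negative factor. The other real points and the pairs of conjugate points contribute positive factors. Hence $c$ is positive on $\Omega$.

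Let $\gamma\in F^*$ be a value of $P$, and set $\psi:=\langle1,1,-\gamma,-\gamma\rangle$. Let $L$ be a residue field of $B\otimes_RF$. By (\ref{monic}) and the relations defining $B$, the form $P$ is a sum of two squares in $L[s,t]$. So $\gamma$ is a sum of two squares in $L$, and $\psi_L$ is hyperbolic. By Scharlau's norm principle \cite[VII, Theorem 4.3]{Lam}, all elements of $N_{L/F}(L^*)$ are similarity factors of $\psi$. The image of $-c$ in $F$ is a product of such norms, for varying $L$. It is therefore a similarity factor of $\psi$, hence a value of $\psi$:
$$-c=y_1^2+y_2^2-\gamma(y_3^2+y_4^2).$$
If $y_3^2+y_4^2\neq0$, we solve for $\gamma$ and use that nonzero sums of two squares form a group. If $y_3^2+y_4^2=0$, then $\langle1,1,c\rangle$ is isotropic over $F$, hence represents $\gamma$.
\end{proof}

Let $\bT\subset\bP^1_\Q$ be the affine curve $\{s^2+t^2\neq0\}$, whose real locus is the circle $\bP^1(\R)$. For $j\geq 0$, set $R_j:=R\otimes_\Q\cO(\bT^j)$ and $\Omega_j:=\Omega\times\bT(\R)^j\subset\Hom(R_j,\R)$.

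\begin{prop}
\label{chain}
Let $B$ be a finite $R_e$-algebra and let $F$ be a field that is a $B$-algebra. Let $u\in B$ have positive real part on the set $Z_B$ associated with $\Omega_e$. Then there exists $c\in R$, positive on $\Omega$, such that the image of $u$ in $F$ can be written
$$x_1^2+\dots+x_{2e+2}^2+c(y_1^2+y_2^2)\quad\textrm{with }x_i,y_i\in F.$$
\end{prop}

\begin{proof}
Let $J$ be the kernel of the map $R_e[t]\to B$ sending $t$ to $u$. A common zero of $J$ in $\Omega_e\times(-\infty,0]$ would define a morphism from $R_e[t]/J\subset B$ to $\R$. By integrality, it would extend to a point of $Z_B$ at which $u\leq0$. So there is no such zero. The ideal $J$ contains a nonconstant monic polynomial $S_0$, whose zero set in $\Omega_e\times\R$ is compact. We can thus find $S_1,\dots,S_l\in J$ such that $S_0,\dots,S_l$ have no common zero in $\Omega_e\times(-\infty,0]$. Replacing $S_0$ by a power, we ensure that $S:=\sum S_i^2$ is monic of even degree $\geq 2$.

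The function $t/S$ is bounded on $\Omega_e\times(-\infty,0]$. For a large integer $\Lambda$, the polynomial $P:=t+\Lambda S$ is therefore positive on $\Omega_e\times\R$, and its homogenization is positive definite on $\Omega_e$. Since $P(u)=u$, Proposition \ref{onestep} provides $c_e\in R_e$, positive on $\Omega_e$, such that $u$ is a value of $\langle1,1,c_e,c_e\rangle$ over $F$.

Let $j\geq 1$, and assume that $c_j\in R_j$ is positive on $\Omega_j$. Write $c_j=P_j/(s^2+t^2)^D$, where $D$ is even and $P_j\in R_{j-1}[s,t]$ is a form of degree $2D$. This form is positive definite on $\Omega_{j-1}$, and the image of $c_j$ in $F$ is one of its values times a square. By Proposition \ref{onestep}, $c_j$ is a value of $\langle1,1,c_{j-1},c_{j-1}\rangle$ over $F$, for some $c_{j-1}\in R_{j-1}$ that is positive on $\Omega_{j-1}$.

Substitute these $e+1$ identities into each other. As products of sums of two squares are sums of two squares, we obtain the proposition with $c=c_0$.
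\end{proof}

\subsection{Level}
\label{level}

Let $A$, $k$ and $F$ be as in Theorem \ref{thgeneral}. That theorem is clear if $-1$ is a square in $F$, and we assume that it is not. Set
$$d:=n+m,\qquad e:=d-1,\qquad r:=\tau(k)+d,$$
where $\tau(k)$ is finite by Proposition \ref{dimplaces}. Let $R\subset A$ be the inverse image of $H(k)$, and let $\Omega:=M(k)\subset\Hom(R,\R)$.

Fix $f_0,\dots,f_N\in F$, not all zero, with $N\geq 1$. Let $X\subset\bP^N_R$ be the scheme attached to $[f_0:\dots:f_N]$ by Lemma \ref{fibers}, and let $X'$ be given by Proposition \ref{projection}. The inverse image of $\bT^e_R$ in $X'$ is the spectrum of a finite $R_e$-algebra $B$. The point $[f_0:\dots:f_N]$ lifts to $X'(F)$, since the equations of $X'$ are linear in the $(s_j,t_j)$. As $-1$ is not a square in $F$, this lift lies in $\Spec(B)$. We use it to view $F$ as a $B$-algebra.

Let $Z:=Z_B$ be the compact space associated with $\Omega_e$. By (D3), every compact space that maps to $\Omega_e$ with finite fibers has dimension $\leq\tau(k)+e=r-1$.

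\begin{prop}
\label{propunit}
If $v\in B$ is positive on $Z^{\R}$, then its image in $F$ is a sum of $p(k)+\tau(k)+3d+1$ squares that are not all zero.
\end{prop}

\begin{proof}
Conjugation acts freely on the compact set $W\subset Z$ where $\mathrm{Re}(v)\leq0$, and the quotient has dimension $\leq r-1$. Applying (D4) to the line bundle defined by this double cover, we get a continuous map $\xi:W\to\R^r\setminus\{0\}$ with $\xi(\bar z)=-\xi(z)$. By Tietze's theorem and antisymmetrization, it extends to a continuous map $\xi:Z\to\R^r$ satisfying the same identity.

For a large real number $\Lambda$, the function $v+\Lambda^2\sum\xi_j^2$ has positive real part on all of $Z$. The functions $\sqrt{-1}\,\Lambda\xi_j$ are equivariant. Approximating them by means of Lemma \ref{approx}, we find $x_1,\dots,x_r\in B$ such that
$$u:=v-(x_1^2+\dots+x_r^2)$$
has positive real part on $Z$. After adding a small rational number to $x_1$, we may assume that $x_1$ is nonzero in $F$.

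Proposition \ref{chain} writes $u$ in $F$ as the sum of $2d$ squares and of $c(y_1^2+y_2^2)$, where $c\in R$ is positive on $M(k)$. The residue of $c$ is positive in every ordering of $k$, hence is a nonzero sum of $p(k)$ squares. As $A$ is Henselian, $c$ is a sum of $p(k)$ squares in $A$. Grouping them in pairs shows that $c(y_1^2+y_2^2)$ is a sum of $p(k)+1$ squares. Altogether we have used $r+2d+p(k)+1$ squares.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thgeneral} (i)]
Choose the $f_i$ so that $\sum f_i^2=0$. Then $X$ lies in the quadric $\{\sum T_i^2=0\}$, and hence $Z^{\R}=\varnothing$. Proposition \ref{propunit} applied to $v=0$ shows that $s(F)\leq p(k)+\tau(k)+3d$.
\end{proof}

\subsection{Pythagoras number}
\label{pythagoras}

We keep the notation of \S\ref{level}.

\begin{proof}[Proof of Theorem \ref{thgeneral} (ii)]
If $F$ is not formally real, use (i) and $p(F)\leq s(F)+1$. Assume that $F$ is formally real, and let $a=\sum f_i^2$ be a nonzero sum of squares. We apply the construction of \S\ref{level} to these $f_i$.

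The pull-back of $\cO_{\bP^N}(-1)$ to $\Spec(B)$ is an invertible $B$-module $L$, with generators $z_1,\dots,z_l$. For $y\in L$, the products $T_iy$ belong to $B$, and their images in $F$ are $f_i\tilde y$ for a unique $\tilde y\in F$. At least one $\tilde z_\nu$ is nonzero.

The module $L$ induces a real line bundle on $Z^{\R}$. By (D4), this bundle has $r$ continuous sections with no common zero. They are linear combinations of the $z_\nu$ with continuous coefficients, which the Stone--Weierstrass theorem allows us to approximate by elements of $B$. We obtain $y_1,\dots,y_r\in L$ with no common zero on $Z^{\R}$. Adding to $y_1$ a small rational multiple of a suitable $z_\nu$, we ensure that $\tilde y_1\neq0$. Then $b:=\sum\tilde y_j^2$ is nonzero.

The element $v:=\sum_{i,j}(T_iy_j)^2\in B$ is positive on $Z^{\R}$, and its image in $F$ is $ab$. By Proposition \ref{propunit}, $ab$ is a sum of $p(k)+\tau(k)+3d+1$ squares. Since $b^{-1}$ is a sum of $r$ squares, Lemma \ref{product} below shows that $a$ is a sum of $p(k)+2\tau(k)+4d$ squares.
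\end{proof}

The following lemma is due to Pfister \cite{Pfister}. We recall the argument.

\begin{lem}
\label{product}
In a field, the product of a sum of $i\geq 1$ squares and of a sum of $j\geq 1$ squares is a sum of $i+j-1$ squares.
\end{lem}

\begin{proof}
Assume that $i\leq j$, and let $2^l$ be the least power of $2$ that is $\geq i$. Sums of $2^l$ squares are stable under products. If $j\leq 2^l$, we conclude since $2^l\leq 2i-1$. Otherwise, split the second factor into a sum of $2^l$ squares and a sum of $j-2^l$ squares, and use induction on $i+j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain} (i) and (ii)]
It is well known that $p(k)\leq2^\delta$. This follows from (\ref{symbol}), because cup product with $\{-1\}$ is injective on $H^i(k)$ for $i>\delta$. If $k$ is not formally real, Hensel's lemma gives $s(F)\leq s(k)\leq 2^\delta$, hence $p(F)\leq2^\delta+1$. Otherwise, apply Theorem \ref{thgeneral} and the bound $\tau(k)\leq\delta$ of Proposition \ref{dimplaces}. The last assertion of (i) holds because $s(F)$ is a power of $2$.
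\end{proof}

\subsection{Subtracting one square}
\label{onemore}

We call divisors on a regular scheme \textit{transverse} at a point if the local equations of those containing it are part of a regular system of parameters. On a proper $A$-scheme, divisors that are transverse along the special fiber are transverse everywhere.

\begin{proof}[Proof of Theorem \ref{thmain} (iii)]
Set $d:=n+m$ and $q:=d+\delta$. Let $a=\sum f_i^2\in F$ be a sum of squares that is not a square. We may assume that $F$ is finitely generated over $\Frac(A)$. We will find $z\in F^*$ and $c\in\Q$ such that $az^2-c^2$ is a sum of $2^{q-1}$ squares.

\smallskip
\textit{The model.} By resolution of singularities \cite{Hironaka}, $F$ is the function field of a regular integral projective $A$-scheme $X$ with the following properties. The map $[f_0:\dots:f_N]$ is a morphism on $X$, so that a rational trivialization identifies the $f_i$ with generating sections of a line bundle $\cL$. We let $\sigma:=\sum f_i^2\in H^0(X,\cL^{\otimes2})$ be the section corresponding to $a$. The reduced special fiber $E$ of $X$ is a divisor, and $\Gamma:=E\cup\{\sigma=0\}$ has simple normal crossings. One has $\dim E\leq d-1$.

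If two components of $\Gamma$ have odd multiplicity in $\ddiv(\sigma)$, blowing up their intersection separates them, and the exceptional divisor has even multiplicity. We may thus assume that the components of odd multiplicity are pairwise disjoint.

\smallskip
\textit{Two sections.} Let $\cH$ be an ample line bundle on $X$ generated by sections $g_j$. For positive rational numbers $c_j$ and $c_{ij}$, set
$$\alpha:=\sum_j c_jg_j^2\in H^0(X,\cH^{\otimes2}),\qquad\beta:=\sum_{i,j}c_{ij}f_ig_j^2\in H^0(X,\cL\otimes\cH^{\otimes2}).$$
Both line bundles are ample, and both linear systems have no base point. The intersections of components of $\Gamma$ that lie in $E$ are smooth over $k$, which has characteristic $0$. We apply Bertini's theorem to them. As tuples of positive rational numbers are Zariski dense, we can choose the coefficients so that $\ddiv(\alpha)$, $\ddiv(\beta)$ and the components of $\Gamma$ are transverse.

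At a point of $X_r$, in local trivializations, one has $\sigma>0$, $\alpha>0$, $f_i^2\leq\sigma$ and $c_jg_j^2\leq\alpha$. For all small enough rational numbers $c>0$, it follows that
\begin{equation}
\label{positivity}
\sigma\alpha^2>c^2\beta^2\quad\textrm{on }X_r.
\end{equation}

\smallskip
\textit{A divisor on the double cover.} Let $Y$ be the normalization of $X$ in $F[\sqrt a]$. Locally on $X$, it is obtained by extracting a square root either of a unit or of a local equation of one component of $\Gamma$. Hence $Y$ is regular and finite over $X$. On $Y$, the divisors $\ddiv(\alpha)$, $\ddiv(\beta)$ and the reduced inverse images of the components of $\Gamma$ are again transverse. The section $\sigma$ acquires a square root $\sqrt\sigma\in H^0(Y,\cL)$. Let $E_Y$ be the reduced special fiber of $Y$, and define
$$\Delta':=\{\alpha\sqrt\sigma=c\beta\}\subset Y.$$

We claim that, for all but finitely many $c\in\Q^*$, the divisors $\Delta'$, $\ddiv(\alpha)$ and the components of $E_Y$ are transverse. Let $y\in\Delta'\cap E_Y$. If $\beta(y)=0$, then $\beta$ is part of a regular system of parameters at $y$ whose other members include local equations of $\ddiv(\alpha)$ and of the components lying over $\Gamma$, when they contain $y$. Up to a unit, $\alpha\sqrt\sigma$ is a nonconstant monomial in these other members. We may therefore replace $\beta$ by $\alpha\sqrt\sigma-c\beta$ in this system. If $\beta(y)\neq0$, then $\alpha(y)\neq0$, and $\Delta'$ is near $y$ a fiber of the function $w:=\alpha\sqrt\sigma/\beta$. By generic smoothness, $w$ has only finitely many critical values on each intersection of components of $E_Y$. This proves the claim.

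Fix $c>0$ satisfying the claim and (\ref{positivity}). Then $\Delta'$ is regular, its special fiber has dimension $\leq d-2$, and $\Delta'_r=\varnothing$ by (\ref{positivity}). Proposition \ref{injective}, applied to $\Delta'$ and to its ample divisor $\{\alpha=0\}$, yields
\begin{equation}
\label{vanishing}
H^{q-1}(\Delta'\setminus\{\alpha=0\})=0.
\end{equation}

\smallskip
\textit{Conclusion.} On $V:=X\setminus\{\beta=0\}$, consider the regular function
$$u:=\sigma\alpha^2/\beta^2-c^2.$$
It is of the form $az^2-c^2$ with $z\in F^*$, and is nonzero since $a$ is not a square. Let $\Delta\subset V$ be its zero scheme. Near $\Delta$, the cover $Y$ is obtained by adjoining the square root $w$ of the unit $u+c^2$. So $\Delta$ is isomorphic to $\{w=c\}$, which is an open subset of $\Delta'\setminus\{\alpha=0\}$. Hence $\Delta$ is regular, and $\{-1\}^{q-1}=0$ in $H^{q-1}(\Delta)$ by (\ref{vanishing}).

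The class $\{-1\}^{q-1}\cupp\{u\}\in H^q(V\setminus\Delta)$ thus has trivial residue along $\Delta$. By purity \cite[Expos\'e XIX, \S 3]{SGA4}, it extends to a class $\xi\in H^q(V)$. Set $U:=E\cap V$, and let $U'\to U\setminus\Delta$ be the \'etale double cover defined by $\sqrt u$. The class $\xi$ vanishes on $U'$. By (\ref{positivity}), $u$ is positive on $U_r$, so its positive square root defines a continuous section of $U'_r\to U_r$. By functoriality, $h_U(\xi|_U)=0$. Proposition \ref{injective} now shows that $\xi=0$. By (\ref{symbol}), $u$ is a sum of $2^{q-1}$ squares in $F$, and $a=(u+c^2)/z^2$ is a sum of $2^{q-1}+1$ squares.
\end{proof}

\subsection{Optimality}
\label{optimality}

The bound of Theorem \ref{thmain} (iii) is attained when $\delta=m=0$ and $n\leq 3$ (see \cite[Proposition 2.6]{Benoist}), and when $n=m=1$ and $\delta\leq1$ (see the examples in the introduction of \cite{BZ}). The lower bounds announced in our introduction follow from the next two propositions, whose methods are standard. For the first, compare \cite[Corollary 2.3]{Hu}.

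\begin{prop}
\label{proplower}
Let $k$ be a formally real field, and let $l\geq 1$ be an integer with $p(k)\geq l$. Set $F:=k((x_1,\dots,x_n))(y_1,\dots,y_m)$, where $n\geq 1$.
\begin{enumerate}[(i)]
\item One has $p(F)\geq l+n+m-1$.
\item If $2^j\leq l+n+m-1$, some quadratic extension of $F$ has finite level $\geq2^j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c\in k^*$ be a sum of squares requiring at least $l$ squares. Set $t_i:=x_i/x_1$ and $L:=k(t_2,\dots,t_n,y_1,\dots,y_m)$. By Cassels' theorem \cite[IX, \S 2]{Lam}, the element $a:=c+\sum_{i\geq2}t_i^2+\sum_i y_i^2$ requires at least $l+n+m-1$ squares in $L$. As $L$ is formally real, the same holds in $L((x_1))$, which contains $F$. This proves (i).

If the Pfister form $\langle1\rangle^{\oplus2^j}$ were isotropic over $F[\sqrt{-a}]$, it would contain $\langle1,a\rangle$ over $F$, and $a$ would be a sum of $2^j-1$ squares. This proves (ii).
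\end{proof}

The second is a formally real version of Merkurjev's construction \cite{Merkurjev}, of the kind used by Hoffmann \cite{Hoffmann}.

\begin{prop}
For every $\delta\geq0$, there is a formally real field $k$ such that $\cd_2(k[\sqrt{-1}])\leq\delta$ and $p(k)\geq 2^\delta$.
\end{prop}

\begin{proof}
If $\delta=0$, take $k=\R$. Assume that $\delta\geq1$, and set $N:=2^\delta$. By Cassels' theorem, $c:=y_1^2+\dots+y_N^2$ is not a sum of $N-1$ squares in $k_0:=\R(y_1,\dots,y_N)$. Consider the formally real extensions $k$ of $k_0$ in which this remains true, that is, such that $\langle1\rangle^{\oplus N}$ is anisotropic over $k[\sqrt{-c}]$. This class of fields is stable under increasing unions, and under extensions of odd degree by Springer's theorem. It is also stable under passage to the function field of a totally indefinite form of rank $>N$. Indeed, orderings extend to such a field, and the subform theorem \cite[X, Theorem 4.5]{Lam} shows that $\langle1\rangle^{\oplus N}$ remains anisotropic. Iterating these operations, we reach a field $k$ with $p(k)\geq N$, whose absolute Galois group is a pro-$2$-group, and over which all totally indefinite forms of rank $>N$ are isotropic.

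Let $\langle1\rangle\oplus\psi$ be a $(\delta+1)$-fold Pfister form over $k$. The form $\psi\oplus\langle-1\rangle$ is totally indefinite of rank $2N$, so $\psi$ represents $1$, and the Pfister form splits over $k':=k[\sqrt{-1}]$. Hence the restriction $H^{\delta+1}(k)\to H^{\delta+1}(k')$ is zero, and the corestriction $H^{\delta+1}(k')\to H^{\delta+1}(k)$ is injective. By \cite[I, Corollary 5.3]{BT} and Voevodsky's theorem, $H^{\delta+1}(k')$ is generated by symbols $\{z\}\cupp\{a_1\}\cupp\cdots\cupp\{a_\delta\}$ with $z\in k'^*$ and $a_i\in k^*$. Their corestrictions are the symbols $\{N_{k'/k}(z)\}\cupp\{a_1\}\cupp\cdots\cupp\{a_\delta\}$. These vanish, because the associated Pfister forms are totally indefinite of rank $2N$. So $H^{\delta+1}(k')=0$. As the absolute Galois group of $k'$ is a pro-$2$-group, we conclude that $\cd_2(k')\leq\delta$.
\end{proof}

\begin{thebibliography}{99}

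\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \textit{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{BKKMP} T. Banakh, Ya. Kholyavka, K. Kuhlmann, M. Machura and O. Potyatynyk, \textit{The dimension of the space of $\R$-places of certain rational function fields}, arXiv:1110.5076.

\bibitem{BT} H. Bass and J. Tate, \textit{The Milnor ring of a global field}, in: Algebraic K-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.

\bibitem{BGvG} K. J. Becher, D. Grimm and J. Van Geel, \textit{Sums of squares in algebraic function fields over a complete discretely valued field}, Pacific J. Math. 267 (2014), 257--276.

\bibitem{BZ} K. J. Becher and M. Zaninelli, \textit{Bounding the Pythagoras number of a field by $2^n+1$}, arXiv:2210.02384.

\bibitem{Becker} E. Becker, \textit{The real holomorphy ring and sums of $2n$-th powers}, in: G\'eom\'etrie alg\'ebrique r\'eelle et formes quadratiques, Lecture Notes in Math. 959, Springer, 1982, 139--181.

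\bibitem{Benoist} O. Benoist, \textit{Sums of squares in function fields over Henselian local fields}, Math. Ann. 376 (2020), 683--692; arXiv:1905.11665.

\bibitem{BenoistQ} O. Benoist, \textit{The Pythagoras number of fields of transcendence degree $1$ over $\Q$}, arXiv:2506.21380.

\bibitem{CDLR} M. D. Choi, Z. D. Dai, T. Y. Lam and B. Reznick, \textit{The Pythagoras number of some affine algebras and local algebras}, J. Reine Angew. Math. 336 (1982), 45--82.

\bibitem{Engelking} R. Engelking, \textit{Dimension theory}, North-Holland, 1978.

\bibitem{Hironaka} H. Hironaka, \textit{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. 79 (1964), 109--326.

\bibitem{Hoffmann} D. W. Hoffmann, \textit{Pythagoras numbers of fields}, J. Amer. Math. Soc. 12 (1999), 839--848.

\bibitem{Hu} Y. Hu, \textit{The Pythagoras number and the $u$-invariant of Laurent series fields in several variables}, J. Algebra 426 (2015), 243--258.

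\bibitem{LamCBMS} T. Y. Lam, \textit{Orderings, valuations and quadratic forms}, CBMS Regional Conf. Ser. in Math. 52, Amer. Math. Soc., 1983.

\bibitem{Lam} T. Y. Lam, \textit{Introduction to quadratic forms over fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

\bibitem{Matsumura} H. Matsumura, \textit{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem{Merkurjev} A. S. Merkurjev, \textit{Simple algebras and quadratic forms}, Math. USSR-Izv. 38 (1992), 215--221.

\bibitem{Pears} A. R. Pears, \textit{Dimension theory of general spaces}, Cambridge Univ. Press, 1975.

\bibitem{Pfister} A. Pfister, \textit{Zur Darstellung von $-1$ als Summe von Quadraten in einem K\"orper}, J. London Math. Soc. 40 (1965), 159--165.

\bibitem{Pourchet} Y. Pourchet, \textit{Sur la repr\'esentation en somme de carr\'es des polyn\^omes \`a une ind\'etermin\'ee sur un corps de nombres alg\'ebriques}, Acta Arith. 19 (1971), 89--104.

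\bibitem{SS} S. Saito and K. Sato, \textit{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. 172 (2010), 1593--1639.

\bibitem{Scheiderer} C. Scheiderer, \textit{Real and \'etale cohomology}, Lecture Notes in Math. 1588, Springer, 1994.

\bibitem{Voevodsky} V. Voevodsky, \textit{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES 98 (2003), 59--104.

\end{thebibliography}

\end{document}
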